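\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\Poi}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Hausdorff measure of degenerate limit sets]{On the Hausdorff measure of limit sets of degenerate Kleinian groups with a cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sullivan conjectured, and Bishop and Jones proved, that the limit set of a degenerate Kleinian group with injectivity radius bounded below has positive finite Hausdorff measure for a gauge taken from the law of the iterated logarithm. We determine what happens in the presence of a cusp, for all totally degenerate punctured torus groups and for their analogues in higher genus. Sullivan's gauge gives measure zero. Every regular gauge gives measure zero or infinity, according to an explicit integral test. Nevertheless, the Patterson--Sullivan measure is a multiple of the Hausdorff measure of an explicit oscillating gauge.
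\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a finitely generated Kleinian group acting on $\Hyp^3$ whose limit set $\Lambda$ is not the whole sphere. Call a gauge function $\psi$ \emph{exact} if $0<\HH^\psi(\Lambda)<\infty$. Suppose first that $G$ is geometrically finite, with Poincar\'e exponent $\delta$. Then $r^\delta$ is exact if no cusp has rank greater than $\delta$ \cite{Sullivan84}, and otherwise no regular gauge is exact \cite{Simmons}.

If $G$ is geometrically infinite, then $\Lambda$ has dimension two \cite{BJ1} and area zero \cite{Agol,CG,Canary}, so no power of $r$ is exact. In 1981 Sullivan \cite{Sullivan81} studied groups whose quotient manifold resembles a half cylinder, and proposed for them the gauge
\begin{equation}\label{sullivan}
\psi(r)=r^2\sqrt{\log(1/r)\,\log\log\log(1/r)}.
\end{equation}
Bishop and Jones \cite{BJ2} proved that \eqref{sullivan} is exact whenever the injectivity radius of $\Hyp^3/G$ is bounded below. This hypothesis rules out cusps as well as short geodesics. It therefore leaves out the most classical examples, the degenerate groups on the boundary of the Bers slice of a punctured torus. To our knowledge it has remained open whether their limit sets have an exact gauge, and whether \eqref{sullivan} is one. We answer both questions.

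By a \emph{totally degenerate once-punctured surface group} we mean a Kleinian group isomorphic to the fundamental group of a once-punctured surface of positive genus, whose parabolic elements are exactly the peripheral ones, and whose domain of discontinuity is nonempty and connected. We assume that it has \emph{i-bounded geometry} (see \S\ref{geometry}). This is automatic for the punctured torus, whatever the ending lamination. In any genus it holds if the lengths of closed geodesics are bounded below.

\begin{theorem}\label{theorem1}
Let $G$ be a totally degenerate once-punctured surface group of i-bounded geometry. Let $\psi$ be a gauge function, write
\begin{equation}\label{Psidef}
\psi(r)=r^2\sqrt{\log(1/r)}\;\Psi\big(\log(1/r)\big),
\end{equation}
and assume that $\Psi$ is eventually monotonic. Then $\HH^\psi(\Lambda)=0$ if the integral
\begin{equation}\label{test}
\int^\infty\frac{dt}{t\,\log t\;\Psi(t)}
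\end{equation}
diverges, and $\HH^\psi(\Lambda)=\infty$ if it converges.
\end{theorem}

\begin{example}
For $\psi(r)=r^2\sqrt{\log(1/r)}\,(\log\log\log(1/r))^a$, the measure of $\Lambda$ is zero if $a\le1$ and infinite if $a>1$. Sullivan's gauge is the case $a=1/2$.
\end{example}

The monotonicity assumption holds for every gauge built from logarithms, exponentials and algebraic operations. It cannot be dropped:

\begin{theorem}\label{theorem2}
Let $G$ be as in Theorem \ref{theorem1}. Put $T_j=2^{j^2}$, and let $\psi_*$ be the gauge given by \eqref{Psidef} with
\[
\Psi_*(t)=\min_{j\ge2}\sqrt{(\log j)\max(t/T_j,\;T_j/t)}.
\]
Then $0<\HH^{\psi_*}(\Lambda)<\infty$, and the restriction of $\HH^{\psi_*}$ to $\Lambda$ is a multiple of the Patterson--Sullivan measure.
\end{theorem}

\begin{remark}
The gauge $\psi_*$ is comparable to \eqref{sullivan} at the sparse scales $r=e^{-T_j}$, and is much larger in between. Informally, two mechanisms can make the Patterson--Sullivan measure unusually dense at a scale $e^{-T}$. One is diffusion along the degenerate end, which gains a factor $\lambda$ with probability about $e^{-c\lambda^2}$. The other is a single excursion into the cusp, which does so with probability about $1/(\lambda\log T)$. The second dominates when all dyadic values of $T$ count, and the first when only the values $T_j$ count. Sums of independent random variables with infinite variance show a similar dichotomy \cite{Kesten}.
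\end{remark}

\begin{corollary}
Let $G$ lie in the closure of a Bers slice of the once-punctured torus. Then $\Lambda$ has an exact gauge. It has one with $\Psi$ eventually monotonic if and only if $G$ is geometrically finite.
\end{corollary}
\begin{proof}
By \cite{Minsky99}, $G$ is geometrically finite or totally degenerate. In the first case all cusps have rank one and $\delta\ge1$, so $r^\delta$ is exact \cite{Sullivan84}. In the second case apply Theorems \ref{theorem1} and \ref{theorem2}.
\end{proof}

\begin{remark}
We do not treat several punctures, accidental parabolics, or ends of higher genus that are not i-bounded.
\end{remark}

The plan of the proof is taken from Simmons \cite{Simmons}. He combines a density theorem with the global measure formula and the Khinchin-type theorem of Stratmann and Velani \cite{SV}. The resulting series does not notice constant factors in the gauge, and this forces a zero--infinity law. The theorems of \cite{SV} require geometric finiteness, so most of our work goes into proving substitutes for them. As in \cite{Sullivan81,BJ2}, we study the measure through its harmonic function. That function grows linearly along the end when there is no cusp \cite{Sullivan81}; we find that the cusp slows it to $x/\sqrt{\log x}$. We also use the associated Doob transform of Brownian motion, which Boulanger \cite{Boulanger} applied to degenerate manifolds without thin parts. Finally, an optimal stopping argument controls the whole of $\Lambda$, and not just a subset of full measure.

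\medskip
{\bf Convention.} We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constants $c,C>0$ may change from line to line, and depend only on $G$ unless we say otherwise. Functions on $M=\Hyp^3/G$ and subsets of $M$ are identified with their lifts to $\Hyp^3$.

\section{Preliminaries}
This section states the three ingredients of the proof. The first is classical. The other two are new, and are proved in Sections \ref{sectionGMF} and \ref{sectionK}.

\subsection{The density theorem and Frostman's lemma}
A \emph{gauge function} is a continuous increasing function $\psi$ with $\psi(0)=0$; only its values near $0$ matter. Let $\HH^\psi_\epsilon(A)$ be the infimum of $\sum\psi(\operatorname{diam}U_i)$ over countable covers of $A\subset S^2$ by sets of diameter at most $\epsilon$, and let $\HH^\psi=\lim_{\epsilon\to0}\HH^\psi_\epsilon$.

\begin{theorem}[\cite{RT}, {\cite[\S II]{Carleson}}]\label{density}
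Let $\Lambda\subset S^2$ be compact, and suppose that $\psi(2r)\le4\psi(r)$.
\begin{itemize}
\item[(i)] If $\mu$ is a probability measure on $\Lambda$ and $\limsup_{r\to0}\mu(B(\xi,r))/\psi(r)\le a$ for $\mu$-a.e. $\xi$, then $\HH^\psi(\Lambda)\gtrsim1/a$.
\item[(ii)] For every small $\epsilon>0$ there is a finite measure $\nu$ on $\Lambda$ such that $\nu(\Lambda)\gtrsim\HH^\psi_\epsilon(\Lambda)$ and $\nu(B(\xi,r))\le\psi(r)$ for all $\xi$ and all $r\le\epsilon$.
\end{itemize}
\end{theorem}
Part (ii) is Frostman's lemma, applied in each cell of a grid of mesh comparable to $\epsilon$.

\subsection{Totally degenerate groups}\label{geometry}
Removing the cusp from $M$ leaves one geometrically finite end and one degenerate end. Following Mj \cite{Mj}, we say that $G$ has \emph{i-bounded geometry} if a neighborhood of the degenerate end is a stack of blocks of the following kind. Each block is the product of a compact surface with an interval. It is glued to its neighbors along its top and bottom, and its side is an annulus on the boundary of the cusp. A block may contain one Margulis tube, of arbitrary radius. With the tubes removed, the blocks are uniformly bi-Lipschitz to finitely many fixed compact connected manifolds.

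Every totally degenerate punctured torus group has this property, by Minsky's model \cite{Minsky99} in the bi-Lipschitz form given by \cite{BCM}. So does every group as above with a lower bound on the lengths of closed geodesics; see \cite{Minsky01,BCM,Mj}. Below, ``tube'' means one of the tubes in the blocks. The volume of a tube is at most half the area of its boundary, so the blocks have bounded volume.

Take upper half-space coordinates $(x,\theta,y)$, with $y>0$, in which the stabilizer of the cusp point $\infty$ is generated by a translation in $\theta$. The domain of discontinuity $\Omega$ contains a half-plane, corresponding to the puncture of $\Omega/G$. The isometric spheres of $G$ have bounded radii and centers in $\Lambda$. After scaling and translating, we may therefore assume that $\Lambda\setminus\{\infty\}\subset\{x\ge1\}$ and that
\[
V=\{y\ge1\}\cup\{x\le0\},
\]
taken modulo the translation, embeds in $M$ and misses the tubes. We take $\{y\ge1\}$ as the cusp, and set $y=1$ on $M\setminus V$. In $(\Hyp^3\cup\Omega)/G$, the complement of $V$ consists of the blocks and a relatively compact set. On $V$ we have
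\[
|\nabla F|^2\,d\mathrm{vol}=(F_x^2+F_\theta^2+F_y^2)\,dx\,d\theta\,dy/y.
\]

The sides of the blocks have bounded diameter and area bounded below, and they fill the cusp boundary as $x\to+\infty$. Interpolating along the stack gives the following.
\begin{itemize}
\item[(G1)] The coordinate $x$ extends from $V$ to a continuous function $X$ on $M$. On $M\setminus V$ it is nonnegative, has bounded gradient, and vanishes near $\Omega/G$. The \emph{slabs} $\{n\le X\le n+1,\ y\le2\}$, $n\ge1$, are compact and have bounded volume.
\end{itemize}
Let $K_n\subset M$ be the closed ball of radius $r_0$ about $(n,0,1)$, and let $K=\bigcup_{n\ge1}K_n$. On $K_n$ we have $X=n+O(1)$ and $y\asymp1$. We fix $r_0$ so large that:
\begin{itemize}
\item[(G2)] The $n$th slab is covered by $K_n$ and by tubes whose boundaries lie in $K_n$.
\item[(G3)] Every point of $M$ lies in $K$, or at depth at least $1$ in the cusp or a tube, or so far from the convex core that it sees $\Lambda$ inside a cone of angular radius $\pi/3$.
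\end{itemize}
We also fix a base point $o\in K$ in the convex hull of $\Lambda$, and use it as the origin of the ball model. Hyperbolic distance is denoted by $d$.

\subsubsection{The global measure formula}
For a nonzero finite measure $\nu$ on $\Lambda$, consider the positive harmonic function
\[
\Poi\nu(z)=\int\Big(\frac{1-|z|^2}{|z-\xi|^2}\Big)^2d\nu(\xi).
\]
The vector $\nabla\log\Poi\nu$ is twice an average of unit vectors pointing to $\Lambda$. So its length is at most $2$, and is at least $1$ in the last case of (G3). If $z'$ is the point of the convex hull nearest to $z$, then every ray from $z$ to $\Lambda$ passes near $z'$, and hence
\begin{equation}\label{projection}
\Poi\nu(z)\asymp e^{-2d(z,z')}\,\Poi\nu(z').
\end{equation}

The Poincar\'e exponent of $G$ is $2$ \cite{BJ1}. Let $\mu$ be a Patterson--Sullivan measure, that is, a $2$-conformal probability measure on $\Lambda$. Then $u=\Poi\mu$ is $G$-invariant. Put
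\[
g(R)=\frac{R}{\sqrt{\log(2+R)}}.
\]

\begin{theorem}[Global measure formula]\label{GMF}
On $\{X\ge1\}\setminus V$ we have $u\asymp g(X)$. On $V$, with $\rho=1+|x|+y$, we have
\[
u\asymp g(\rho)\quad\text{if }x>0,\qquad u\asymp(y/\rho)^2g(\rho)\quad\text{if }x\le0.
\]
Moreover, $\mu$ is the only $2$-conformal probability measure on $\Lambda$.
\end{theorem}

Let $Z=\max(1,X,y)$. It follows that $u\lesssim g(Z)$ on $M$, and that $u\asymp g(Z)\gtrsim1$ on $K$, on the tubes, and on the convex core.

\subsubsection{A Khinchin-type theorem}
Let $\PP^0_z$ be the law of Brownian motion $(\gamma_s)_{s\ge0}$ with generator $\Delta$, started at $z$. Let $\PP_z$ be the law of the \emph{$u$-process}, whose generator is $\LL=\Delta+2\nabla\log u\cdot\nabla$. Thus $\LL(F/u)=\Delta F/u$. If $\sigma$ is a stopping time and $E\subset\{\sigma<\infty\}$ is determined by time $\sigma$, then
\begin{equation}\label{doob}
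\PP_z(E)=\EE^0_z[u(\gamma_\sigma);E]/u(z).
\end{equation}
Let $\tau_N$ be the hitting time of $\{u\ge N\}$.

\begin{theorem}[Khinchin-type theorem]\label{khinchin}
Let $T$ be large, and let $1\le\lambda\le(\log T)^{1/20}$.
\begin{itemize}
\item[(i)] We have
\[
\PP_o(\tau_{\lambda\sqrt T}\le T)\lesssim\min\Big(e^{-c\lambda}+\frac1{\lambda\log T},\ \ e^{-c\lambda^2}+\frac{\lambda^2}{\log T}\Big).
\]
\item[(ii)] From any $z\in B(o,T)$, the $u$-process hits $\{u\ge\lambda\sqrt{1+d(o,\cdot)}\}$ before leaving $B(o,T^{11})$ with probability at least $c/\lambda$.
\item[(iii)] From any $z\in B(o,cT)$, the $u$-process hits $\{u\ge\lambda\sqrt T\}$ before leaving $B(o,T)$ with probability at least $e^{-C\lambda^2}$.
\item[(iv)] If $z\in B(o,T)$, $N\ge2$, and $\sigma\le\tau_N$ is a stopping time, then $\EE_z\,d(o,\gamma_\sigma)\lesssim T+N^2$.
\end{itemize}
\end{theorem}

\section{Proof of Theorems \ref{theorem1} and \ref{theorem2}}
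Write $\psi(r)=r^2\Phi(\log(1/r))$, so that $\Phi(t)=\sqrt t\,\Psi(t)$. In the next two lemmas, $\Phi$ is any positive nondecreasing function on $[1,\infty)$ for which $\psi$ is a gauge.

\begin{lemma}\label{lower}
If $\PP_o$-almost surely $u(\gamma_s)\le a\Phi(s)$ for all large $s$, then $\HH^\psi(\Lambda)\gtrsim1/a$.
\end{lemma}
\begin{proof}
We have $\PP_o=\int\PP^\xi_o\,d\mu(\xi)$, where $\PP_o^\xi$ is Brownian motion conditioned to converge to $\xi$. So the hypothesis holds $\PP^\xi_o$-almost surely for $\mu$-a.e. $\xi$. Fix such a $\xi$, and let $\xi_t$ be the point at distance $t$ from $o$ on the ray to $\xi$.

Under $\PP_o^\xi$, the Busemann function of $\xi$ is a Brownian motion with drift $2$ toward $\xi$. Hence $d(o,\gamma_s)\ge s+1$ for all large $s$. Ordinary Brownian motion hits $B(\xi_t,1)$ with probability $\asymp e^{-2t}$, so the conditioned one does so with probability $\gtrsim1$. Given any sequence $t_n\to\infty$, it therefore hits infinitely many of the balls $B(\xi_{t_n},1)$ with positive probability. At a late hit we have $s\le t_n$, and so
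\[
u(\xi_{t_n})\le e^2u(\gamma_s)\le e^2a\,\Phi(t_n).
\]
Thus $\limsup u(\xi_t)/\Phi(t)\le e^2a$. Since $\mu(B(\xi,e^{-t}))\lesssim e^{-2t}u(\xi_t)$, Theorem \ref{density}(i) applies.
\end{proof}

For the upper bounds, take $\nu$ from Theorem \ref{density}(ii), assume that it is nonzero, and put
\[
v=\Poi\nu,\qquad w=v/u,\qquad H(t)=\sup_{B(o,t)}w.
\]
These functions need not be $G$-invariant. Note that $H$ is nondecreasing and $H\ge w(o)=\nu(\Lambda)$.

\begin{lemma}\label{stopping}
There is a constant $C_0$, independent of $\nu$, such that $v\le C_0\Phi(d(o,\cdot))$ outside some compact set. There is a constant $C_\nu$ such that $v$ and $w$ are at most $C_\nu\Phi(1+d(o,\cdot))$ everywhere. Moreover, let $t\le t'$ be large.
\begin{itemize}
\item[(i)] Suppose that from every point of $B(o,t)$ the $u$-process hits $\{w\le a\}$ before leaving $B(o,t')$ with probability at least $p$. Then
\[
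(H(t)-a)^+\le(1-p)(H(t')-a)^+.
\]
\item[(ii)] Suppose that $\Phi(1+s)\le\Theta(s)$ on $[0,t']$, where $\Theta$ is concave and increasing on $[0,\infty)$. Then for $N\ge2$,
\[
H(t)\le C_\nu\Big(\frac{\Theta(C(t+N^2))}{N}+\frac{C(t+N^2)}{t'}\,\Phi(1+t')\Big).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $z=\xi_t$, where now $\xi$ is any point of $S^2$. Then
\[
v(z)\lesssim\sum_{j\ge0}e^{2t-4j}\,\nu(B(\xi,e^{j-t})).
\]
The terms with $e^{j-t}\le\epsilon$ are at most $e^{-2j}\Phi(t)$. The others add up to $O(e^{-2t}\epsilon^{-4}\nu(\Lambda))$. This proves the bounds on $v$. By \eqref{projection} we have $w(z)\asymp w(z')$, where $u(z')\gtrsim1$ and $d(o,z')\le d(o,z)$. This proves the bound on $w$.

Since $\LL w=0$, we have $w(z)=\EE_zw(\gamma_\sigma)$ for every stopping time $\sigma$ that is at most the exit time from $B(o,t')$. This gives (i). For (ii), let $\sigma$ be the minimum of that exit time and $\tau_N$. If $\sigma=\tau_N$, then $w(\gamma_\sigma)\le C_\nu\Theta(d(o,\gamma_\sigma))/N$. Otherwise $d(o,\gamma_\sigma)=t'$. Now use Theorem \ref{khinchin}(iv) with the inequalities of Jensen and Markov.
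\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
If $\Psi$ is eventually nonincreasing, then \eqref{test} diverges, and the result follows by comparison with the case $\Psi=1$. So we may assume that $\Psi$ is nondecreasing.

Suppose that \eqref{test} converges. Fix $a>0$, and let $\lambda_k=\min(a\Psi(2^{k-1}),k^{1/21})$. Then $\sum1/(k\lambda_k)<\infty$. Since $\lambda_k$ is nondecreasing,
\[
\frac{\log k}{\lambda_k}\lesssim\sum_{\sqrt k\le j\le k}\frac1{j\lambda_j}\to0,
\]
so $\sum e^{-c\lambda_k}<\infty$ as well. Apply the first bound in Theorem \ref{khinchin}(i) with $T=2^k$ and $\lambda=\lambda_k$. By the Borel--Cantelli lemma, almost surely $u(\gamma_s)\le\sqrt2\,a\Phi(s)$ for all large $s$. Lemma \ref{lower} gives $\HH^\psi(\Lambda)\gtrsim1/a$, and $a$ was arbitrary.

Suppose next that \eqref{test} diverges but $\HH^\psi(\Lambda)>0$. Fix a nonzero $\nu$ as above, and let constants depend on it. Put
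\[
t_n=2^{11^n},\qquad\Psi_n=\Psi(1+t_n),\qquad H_n=H(t_n).
\]
Divergence of \eqref{test} means that $\sum1/\Psi_n=\infty$. Lemma \ref{stopping}(ii), with $t=N=t_n$, $t'=t_{n+1}$ and $\Theta(s)=\Psi_{n+1}\sqrt{1+s}$, gives $H_n\lesssim\Psi_{n+1}$. We can therefore choose $C_1\ge2C_\nu$ such that
\[
\lambda:=C_1\Psi_{n+2}/H_{n+1}\ge1
\]
for all large $n$. At points of $B(o,t_{n+1})$ where $u\ge\lambda\sqrt{1+d(o,\cdot)}$, we have $w\le C_\nu\Psi_{n+1}/\lambda\le H_{n+1}/2$.

If $n$ is large and $\Psi_{n+2}\le n^2$, then $\lambda\lesssim n^2$, so Theorem \ref{khinchin}(ii) applies with $T=t_n$. Lemma \ref{stopping}(i) then gives $H_n\le(1-c/\lambda)H_{n+1}$, whence
\[
\frac1{H_n}\ge\frac1{H_{n+1}}+\frac{c}{C_1\Psi_{n+2}}.
\]
For the remaining $n$ we still have $1/H_n\ge1/H_{n+1}$, and these $n$ contribute a finite amount to $\sum1/\Psi_{n+2}$. Summing over $n$ gives $1/H_n=\infty$, a contradiction.
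\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
Here
\[
\Phi(t)=\min_{j\ge2}\sqrt{\log j}\,\max\big(\sqrt{T_j},\;t/\sqrt{T_j}\big).
\]
Thus $\Phi$ is nondecreasing and $\Phi(t)/t$ is nonincreasing. It follows that $\psi_*$ is a gauge and that $\psi_*(ar)/\psi_*(r)\to a^2$ as $r\to0$, for every $a>0$.

\emph{Positivity.} Let $\kappa$ be a large constant, and consider the events
\[
E_k=\{\tau_{\lambda_k2^{k/2}}\le2^k\},\qquad\lambda_k=\kappa\Psi_*(2^k).
\]
If $\lambda_k>\log^2k$, apply the first bound in Theorem \ref{khinchin}(i) with $\lambda=\log^2k$. It gives $\PP_o(E_k)\lesssim1/(k\log^2k)$.

If $\lambda_k\le\log^2k$, let $j$ attain the minimum defining $\Psi_*(2^k)$. Then $|k-j^2|\lesssim\log\log k$, so each $j$ accounts for $O(\log j)$ values of $k$. Since $\lambda_k^2\ge\kappa^2\log j$, the second bound gives $\PP_o(E_k)\lesssim j^{-c\kappa^2}+j^{-2}\log^4j$.

Hence $\sum\PP_o(E_k)<\infty$. Almost surely $u(\gamma_s)\le2\kappa\Phi(s)$ for all large $s$, and Lemma \ref{lower} gives $\HH^{\psi_*}(\Lambda)>0$.

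\emph{Finiteness.} Fix a small $\epsilon$, take the corresponding $\nu$, and put $H_j=H(T_j)$. Apply Lemma \ref{stopping}(ii) with
\[
t=N^2=T_j,\qquad\Theta(s)=\sqrt{\log j}\,\big(\sqrt{T_j}+(1+s)/\sqrt{T_j}\big),\qquad t'=T_n,
\]
and let $n\to\infty$. Since $\Phi(1+T_n)/T_n\to0$, we get $H_j\lesssim C_\nu\sqrt{\log j}$.

Choose $c_1>0$ so that Theorem \ref{khinchin}(iii), with $T=T_j$ and $\lambda=c_1\sqrt{\log j}$, gives probability at least $j^{-1/2}$. For large $j$, the set $\{u\ge\lambda\sqrt{T_j}\}$ misses the compact set of Lemma \ref{stopping}. So on its intersection with $B(o,T_j)$ we have $w\le a:=C_0/c_1$. By Lemma \ref{stopping}(i),
\[
(H_{j-1}-a)^+\le(1-j^{-1/2})(H_j-a)^+
\]
for all large $j$. The product of these factors decays like $e^{-c\sqrt j}$, which beats $\sqrt{\log j}$. Hence $H_j\le a$, and $\HH^{\psi_*}_\epsilon(\Lambda)\lesssim w(o)\le a$. As $a$ does not depend on $\epsilon$, the measure is finite.

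Finally, the relation $\psi_*(ar)/\psi_*(r)\to a^2$ implies that $\HH^{\psi_*}|_\Lambda$ is $2$-conformal; see the last lemma of \cite{Simmons}, whose proof uses only this limit. By Theorem \ref{GMF} it is a multiple of $\mu$.
\end{proof}

\section{Proof of the global measure formula}\label{sectionGMF}
Let $U(x,y)$ be the average of $u$ over $\theta$. Integrating the Poisson kernel in $\theta$ gives
\begin{equation}\label{poisson}
U(x,y)=\int P_y(x-s)\,dm(s)+m_\infty y^2,\qquad P_y(x)=\frac{y^2}{2(x^2+y^2)^{3/2}}.
\end{equation}
Here $\int P_y=1$, the measure $m$ is nonzero and supported on $[1,\infty)$, and $m_\infty\ge0$ accounts for a possible atom of $\mu$ at $\infty$. Put $f(x)=U(x,1)$. Since $f(0)<\infty$, we have $\int s^{-3}dm<\infty$.

Apply Lemma \ref{harnack} below to $u$, and use the ordinary Harnack inequality on each $K_n$ and the maximum principle in the tubes. For large $j$ this shows that $u\asymp f(2^j)$ on $\{2^j\le X\le2^{j+1},\ y\le2\}$. Together with the Cauchy--Schwarz inequality, the same lemma gives
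\begin{equation}\label{gradient}
\int_{\{2^j\le X\le2^{j+1}\}\setminus V}|\nabla u|\lesssim2^{j/2}f(2^j)\,(j2^{-j})^{1/2}=\sqrt j\,f(2^j).
\end{equation}

The functions $\varphi_k(s)=(1-|\log_2s-k|)^+$, $k\ge0$, add up to $1$ on $[1,\infty)$. Let
\[
a_k=\int\varphi_k(s)\,\frac{s\,dm(s)}{(1+s^2)^{3/2}}.
\]
Integrating \eqref{poisson} over dyadic intervals in $x$, with $y=1$, gives
\begin{equation}\label{compare}
2^ja_j\lesssim f(2^j)\lesssim1+2^j\sum_{|i-j|\le2}a_i.
\end{equation}

\emph{Step 1: a flux identity.} Apply Green's formula on $M\setminus V$ to $u$ and $(R-X)^+$. The boundary has three parts: the horospherical part $\{y=1,\ x\ge0\}$, the wall $\{x=0,\ y\le1\}$, and a relatively compact part of $\Omega/G$. On the last two, $(R-X)^+=R$.

On the wall we have $0<u_x\lesssim y^2$, because $\Lambda$ lies to its right. Near a point of $\Omega$, the function $u$ is the square of the height times a smooth positive function. So the total outward flux of $\nabla u$ through these two parts is finite and negative. We obtain a constant $c_2>0$ such that
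\begin{equation}\label{flux}
\int_0^R(R-x)\,U_y(x,1)\,dx=c_2R+O\Big(\int_{\{0<X<R\}\setminus V}|\nabla u|\Big).
\end{equation}
Let $q(x)=\frac12(1+x^2)^{-1/2}$. Direct differentiation shows that $\partial_yP_y|_{y=1}=q''$. The left side of \eqref{flux} is therefore $m_\infty R^2$ plus the $m$-integral of
\begin{equation}\label{kernel}
\int_0^R(R-x)\,q''(x-s)\,dx=q(R-s)-q(s)-\frac{Rs}{2(1+s^2)^{3/2}}.
\end{equation}

\emph{Step 2: a recursion.} Multiply \eqref{flux} by $\varphi_k(R)R^{-2}/\log2$ and integrate in $R$. Note that $\int\varphi_k(R)\,dR/R=\log2$.

For $s>2^{k+2}$, the left side of \eqref{kernel} is positive and $\asymp R^2s^{-3}$. These $s$, together with $m_\infty$, contribute a term
\[
\eta_k\asymp2^k\Big(m_\infty+\int_{s>2^{k+2}}s^{-3}dm\Big),\qquad\eta_k\ge0.
\]
For $s\le2^{k+2}$ we use the right side of \eqref{kernel}. The function $\varphi_k(R)R^{-2}$ has size $O(4^{-k})$ and Lipschitz constant $O(8^{-k})$, and $\int_{-L}^Lq=\log L+O(1)$ for $L\ge1$. Therefore
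\[
\frac1{\log2}\int q(R-s)\,\varphi_k(R)\,\frac{dR}{R^2}=k\,\varphi_k(s)\,\frac{s}{(1+s^2)^{3/2}}+O(4^{-k}).
\]
The term $q(s)$ contributes $O(2^{-k}/s)$. The last term of \eqref{kernel}, once integrated against $m$, contributes $-\frac12\sum_{j\le k}a_j+O(a_{k+1}+a_{k+2})$. The error in \eqref{flux} is bounded by \eqref{gradient} and \eqref{compare}. Altogether,
\begin{equation}\label{recursion}
k\,a_k+\eta_k=\tfrac12A_k+O(\sqrt k\,e_k),
\end{equation}
where
\[
A_k=2c_2+\sum_{j\le k}a_j,\qquad e_k=2^{-k}\Big(k+\sum_{j\le k+3}2^ja_j\Big).
\]

\emph{Step 3: solving the recursion.} By \eqref{compare} and the relation $f(2^{j+1})\asymp f(2^j)$, we have
\[
a_{k+1}+a_{k+2}+a_{k+3}\lesssim2^{-k}f(2^{k-2})\lesssim A_k.
\]
So $A_{k+3}\lesssim A_k$ and $e_k\lesssim A_k$. Since $\eta_k\ge0$, \eqref{recursion} gives $a_k\lesssim A_k/\sqrt k$, and hence $e_k\lesssim A_k/\sqrt k$. A second use of \eqref{recursion} gives $a_k\lesssim A_k/k$ and $\eta_k\lesssim A_k$, and hence $e_k\lesssim A_k/k$.

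In particular $A_{k+1}/A_k=1+O(1/k)$, so $A_k$ grows at most polynomially. This forces $m_\infty=0$. Then $\eta_k\lesssim\sum_{j>k}2^{k-j}a_j\lesssim A_k/k$. Now \eqref{recursion} reads
\[
A_k-A_{k-1}=a_k=\frac{A_k}{2k}\big(1+O(k^{-1/2})\big).
\]
Since $\sum k^{-3/2}<\infty$, we conclude that $A_k\asymp\sqrt k$ and $a_k\asymp1/\sqrt k$ for large $k$. By \eqref{compare}, $f(R)\asymp g(R)$ for $R\ge1$. This proves the formula on $\{X\ge1\}\setminus V$.

\emph{Step 4: conclusion.} On $V$ we have $u\asymp U$. This is Harnack's inequality if $y\ge1$, and is clear from the Poisson kernel if $x\le0$. For $x\le0$, \eqref{poisson} and the estimate for $a_k$ give
\[
U\asymp y^2\int(\rho+s)^{-3}dm(s)\asymp(y/\rho)^2g(\rho).
\]
For $y\ge1$ we have $P_y*P_1\asymp P_y$, so $U(\cdot,y)\asymp P_y*f$. If $x>0$, this is $\asymp g(\rho)$.

The argument applies to every nonzero $2$-conformal measure on $\Lambda$, with constants depending on the measure. So the Poisson integrals $u_1,u_2$ of two such measures are comparable on the convex core, and by \eqref{projection} everywhere. Let $a$ be the largest number with $u_1\ge au_2$. If $u_1-au_2$ were nonzero, it would be the Poisson integral of another such measure. It would then be $\gtrsim u_2$, contradicting the choice of $a$. \qed

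\section{Proof of the Khinchin-type theorem}\label{sectionK}
\subsection{Time and distance}
The function $F=\log\cosh d(z,\cdot)$ on $\Hyp^3$ satisfies $|\nabla F|\le1$ and $\LL F\le7$. By It\^o's formula and the exponential martingale inequality, for all stopping times $\sigma$ and all $r>0$,
\begin{equation}\label{speed}
\EE_z\,d(z,\gamma_\sigma)\le1+7\,\EE_z\sigma,\qquad\PP_z\big(\exists s:\ d(z,\gamma_s)>8s+r+1\big)\le e^{-r}.
\end{equation}
Since $u\asymp g(n)$ on $K_n$, Lemma \ref{occupation}, \eqref{doob} and the strong Markov property give
\begin{equation}\label{occ}
\EE_z\int_0^\infty\one_{K_n}(\gamma_s)\,ds\lesssim\frac n{\log(2+n)}\qquad\text{for all }z.
\end{equation}
Only the $K_n$ with $n\lesssim N\sqrt{\log N}$ meet $\{u\le N\}$. Hence, for $N\ge2$,
\begin{equation}\label{occ2}
\EE_z\int_0^\infty\one_{K\cap\{u\le N\}}(\gamma_s)\,ds\lesssim N^2.
\end{equation}
The next lemma says that the $u$-process spends a definite fraction of its time in $K$.

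\begin{lemma}\label{lyapunov}
If $t\ge1$, $z\in B(o,t)$, $N\ge2$, and $\sigma\le\tau_N$ is a stopping time, then
\[
\EE_z\sigma\lesssim t+\log N+\EE_z\int_0^\sigma\one_K(\gamma_s)\,ds.
\]
\end{lemma}
\begin{proof}
We may assume that $u(z)<N$. The depth in the cusp or in a tube has Laplacian at most $-2$, in the weak sense. Compose it with a smooth convex function that vanishes on $(-\infty,0]$ and has slope $1$ on $[1,\infty)$. This gives $b\ge0$ on $M$ with $|\nabla b|\le1$ and $\Delta b\le C$, such that $\Delta b\le-2$ at depth at least $1$.

Let $F=b-\kappa\log u$. Since $\LL\log u=|\nabla\log u|^2$,
\[
\LL F\le\Delta b+2|\nabla\log u|-\kappa|\nabla\log u|^2.
\]
For a large constant $\kappa$, this is at most $-1$ wherever the depth is at least $1$ or $|\nabla\log u|\ge1$. By (G3), $\LL F\le-1+C\one_K$. Also $F(z)\lesssim t$, and $F(\gamma_s)\ge-\kappa\log N$ for $s\le\sigma$. Dynkin's formula finishes the proof.
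\end{proof}

Part (iv) of Theorem \ref{khinchin} follows from this lemma, \eqref{speed} and \eqref{occ2}.

\subsection{The upper bound}
Let $K^+$ be the union of $K$ and the tubes. We first bound the probability of overshooting a level of $X$ by way of the cusp.

\begin{lemma}\label{overshoot}
Let $R,D\ge4$, and let $z\in K^+$ satisfy $Z(z)\le R$. Let $\sigma$ be the hitting time of $\{X\ge R,\ y\le2\}$. Then
\[
\PP_z\big(Z\text{ reaches }R+D\text{ by time }\sigma\big)\lesssim\frac{R(R+D)}{D^2\log R}.
\]
\end{lemma}
\begin{proof}
The function $h=P_y*(g\one_{[R+D/2,\infty)})$ is harmonic in the cusp. Let $F=\zeta(y)h$, where $\zeta\ge0$ is smooth, vanishes for $y\le1$, and equals $1$ for $y\ge2$. This is a smooth function on $M$. Put $\beta=g(R+D)/D^2$.

For $x\le R$ and $y\asymp1$ we have $|\nabla h|\le2h\lesssim\beta$. Hence $F(z)/u(z)\lesssim\beta$. Also, before time $\sigma$ we have $|\Delta F|\lesssim\beta\one_J$ along the path, where $J=\{1\le y\le2,\ x\le R\}$.

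If $Z$ reaches $R+D$ by time $\sigma$, it first does so at a point with $y\ge2$. At such a point $F\gtrsim u$, by Theorem \ref{GMF}. Indeed, if $x=R+D$, then $h\ge g(x)/2$. If $y=R+D$, then the interval $[2\rho,4\rho]$ contributes $\gtrsim(y/\rho)^2g(\rho)$ to $h$. By Dynkin's formula for $F/u$, the probability in question is
\[
\lesssim\beta\Big(1+\EE_z\int_0^\infty\frac{\one_J}{u}(\gamma_s)\,ds\Big).
\]
By \eqref{occ}, the part of $J$ with $x\ge0$ contributes $\lesssim\sum_{n\le R}n/(g(n)\log(2+n))\lesssim g(R)$ to the expectation.

By \eqref{doob}, the part with $x<0$ contributes $1/u(z)$ times the expected time that ordinary Brownian motion spends there. This is $O(1)$. Indeed, from any point of that part, Brownian motion has probability $\gtrsim1$ of leaving it within unit time and descending inside $V$ to $\Omega$ without returning. The total is $\lesssim\beta g(R)$, as required.
\end{proof}

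\begin{lemma}\label{chain}
Let $\ell$ be large, let $\alpha=\ell^{-2}\log\ell$, and let $8\le L\le(\log\ell)^{1/7}$. If $z\in K$ and $Z(z)\le\ell$, then for every $T>0$,
\[
\PP_z\big(Z\text{ reaches }L\ell\text{ by time }T\big)\lesssim e^{\alpha T-cL}+\frac{\min(e^{\alpha T},L^2)}{L\log\ell}.
\]
\end{lemma}
\begin{proof}
Put $\sigma_0=0$ and $R_0=\ell$. Let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which $X\ge R_i+\ell$ and $y\le2$, and let $R_{i+1}=X(\gamma_{\sigma_{i+1}})$. Call $[\sigma_i,\sigma_{i+1}]$ the $i$th \emph{step}. Let $D_i$ be the supremum of $Z-R_i-\ell$ during that step, and call the step \emph{long} if $D_i>\ell$.

For $i\ge1$ we have $R_i\ge2\ell$, and the $i$th step must exit the box $Q(R_i,\ell)$ of Section \ref{sectionaux}. On this box $u\asymp g(R_i)$. So by \eqref{doob}, Lemma \ref{exit} holds for the $u$-process as well. Iterating it gives $\EE_ze^{-\alpha\sigma_i}\lesssim e^{-ci}$, and hence
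\[
\PP_z(\sigma_i\le T)\lesssim e^{\alpha T-ci}.
\]
Let $n=\lfloor L/8\rfloor$, and consider only the steps with $i<n$ and $\sigma_i\le T$. We exclude three events.

(a) $\sigma_n\le T$. This has probability $\lesssim e^{\alpha T-cL}$.

(b) The first long step has $D_i\ge L\ell/2$. At this step $R_i\le(2i+1)\ell$. By Lemma \ref{overshoot}, the probability is
\[
\lesssim\sum_{i<n}\PP_z(\sigma_i\le T)\,\frac{i+1}{L\log\ell}\lesssim\frac{\min(e^{\alpha T},L^2)}{L\log\ell}.
\]

(c) There are two long steps, and the first has $D_i<L\ell/2$. The first two long steps then both start with $R_i\le L\ell$. By Lemma \ref{overshoot}, a step with $R_i\le L\ell$ is long with conditional probability $\lesssim L^2/\log\ell$. Summing over pairs of steps gives probability $\lesssim L^6/\log^2\ell\le1/(L\log\ell)$.

Outside these events, $Z\le\ell+2n\ell+L\ell/2<L\ell$ up to time $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{khinchin}(i)]
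Since $u\lesssim g(Z)$, the inequality $u\ge\lambda\sqrt T$ forces $Z\ge c_3\lambda\sqrt{T\log T}$ for some constant $c_3>0$. For the first bound, apply Lemma \ref{chain} with $\ell=\sqrt{T\log T}$ and $L=c_3\lambda$. Then $\alpha T\le1$.

For the second bound, take $\ell=\kappa\sqrt{T\log T}/\lambda$ and $L=c_3\lambda^2/\kappa$. Then $\alpha T\le\lambda^2/\kappa^2$, which is at most $cL/2$ if the constant $\kappa$ is large. In either case the claim is trivial if $L<8$.
\end{proof}

The proof shows that (i) also holds for every starting point $z\in K$ with $Z(z)\le T^{1/3}$.

\subsection{The lower bounds}
\begin{proof}[Proof of Theorem \ref{khinchin}(ii)]
Write $t$ for the number $T$ of the statement. Run the process until it hits $K$ or $\{u\ge t^2\}$. By Lemma \ref{lyapunov} and \eqref{speed}, with probability at least $1/2$ this happens before it leaves $B(o,Ct)$. In the second case it is then in the target set. So we may assume that the starting point $z$ lies in $K\cap B(o,Ct)$ and that $u(z)\le t^2$.

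Let $\sigma^*$ be the first time $s$ at which $u(\gamma_s)\ge4\lambda\sqrt{s+t^2}$, and let $p=\PP_z(\sigma^*\le2t^{10})$. By \eqref{speed}, outside an event of probability $e^{-t}$ we have $1+d(o,\gamma_s)\le16(s+t^2)$ for all $s$. It is therefore enough to show that $p\gtrsim1/\lambda$. We may assume that $p\le1/4$.

For $T\in[t^9,t^{10}]$, put $\sigma_T=\min(T,\sigma^*,\tau_{\kappa\sqrt T})$. By (i), we can fix $\kappa$ so that $\sigma_T=T$ with probability at least $1/2$. By Lemma \ref{lyapunov}, the expected time spent in $K$ before $\sigma_T$ is at least $2\epsilon T$, for some constant $\epsilon\in(0,1/2]$. Thus
\begin{equation}\label{visits}
\int_{\epsilon T}^T\PP_z(s<\sigma_T,\ \gamma_s\in K)\,ds\ge\epsilon T.
\end{equation}

Fix $y_0\ge2$ with $y<y_0$ on $K$. For $s\in[\epsilon t^9,t^{10}]$ put $Y=\kappa'\lambda\sqrt{s\log s}$, where $\kappa'$ is a large constant. Let $E_s$ be the following event. At time $s+1$ the path lies in $\{x\ge0,\ 2y_0\le y\le3y_0\}$. It then reaches $\{x\ge0,\ y=Y\}$ by time $s+t$, without dropping to height $y_0$. By Theorem \ref{GMF} and the choice of $\kappa'$, the time $\sigma^*$ is no later than this arrival.

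Suppose that $\gamma_s\in K$, and consider ordinary Brownian motion. The first requirement has probability $\gtrsim1$. Since $y^2$ is a local martingale, height $Y$ is then reached before $y_0$ with probability $\asymp Y^{-2}$. Given this, $\log y$ is a Brownian motion conditioned to rise, and the expected duration is $O(\log Y)=o(t)$. Given the path of $y$, the displacement in $x$ is symmetric. So $E_s$ has probability $\gtrsim Y^{-2}$. By \eqref{doob}, on $\{s<\sigma_T,\ \gamma_s\in K\}$ with $s\ge\epsilon T$,
\begin{equation}\label{jump}
\PP_z(E_s\mid\mathcal F_s)\gtrsim\frac{g(Y)}{Y^2\,u(\gamma_s)}\gtrsim\frac1{\lambda T\log T}.
\end{equation}

Let $\mathcal S$ be the set of $s\in[\epsilon t^9,t^{10}]$ such that $s<\sigma^*$, $\gamma_s\in K$, and $E_s$ occurs. If $s\in\mathcal S$, then the path avoids $K$ from time $s+1$ until time $\sigma^*$. Hence $\mathcal S$ has diameter at most $1$. It is empty unless $\sigma^*\le2t^{10}$. So $p$ is at least the expected length of $\mathcal S$. Summing \eqref{visits} and \eqref{jump} over the powers $T$ of $1/\epsilon$ in $[t^9,t^{10}]$ gives
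\[
p\gtrsim\sum_T\frac1{\lambda\log T}\gtrsim\frac1\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{khinchin}(iii)]
We show that if $z\in B(o,T)$ and $1\le\lambda\le\log T$, then
\begin{equation}\label{gaussian}
\PP_z(\tau_{\lambda\sqrt T}\le CT)\ge e^{-C\lambda^2}.
\end{equation}
Part (iii) follows on replacing $(T,\lambda)$ by $(cT,\lambda/\sqrt c)$ for a small constant $c$, and using \eqref{speed} with $r=cT$.

Put $\tau=\tau_{\lambda\sqrt T}$. Run the process until time $\tau$ or until it hits $K\cap\{u\ge\sqrt T\}$. By Lemma \ref{lyapunov} and \eqref{occ2}, this takes expected time $O(T)$. So we may assume that $z\in K_n$ and $\sqrt T\le u(z)<\lambda\sqrt T$. Then $\sqrt{T\log T}\lesssim n\lesssim\lambda\sqrt{T\log T}$.

Let $\ell=\sqrt{T\log T}/(\kappa\lambda)$ with $\kappa$ a large constant, and let $\alpha=\ell^{-2}\log\ell$. Then $\alpha T\ge\kappa^2\lambda^2/3$. The function $\phi=\EE^0_\bullet e^{-\alpha\tau}$ satisfies $\Delta\phi\le\alpha\phi$ weakly on $M$. It equals $1$ on $K_{n'}$ for some $n'$ with $n\le n'\lesssim\lambda\sqrt{T\log T}$.

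Applying Lemma \ref{harnack} in $O(\kappa\lambda^2)$ consecutive boxes gives $\phi(z)\ge e^{-C\kappa\lambda^2}$, with $C$ independent of $\kappa$. For large $\kappa$, therefore,
\[
\PP^0_z(\tau\le T)\ge\phi(z)-e^{-\alpha T}\ge\tfrac12e^{-C\kappa\lambda^2}.
\]
Since $u(\gamma_\tau)\ge u(z)$, \eqref{doob} gives \eqref{gaussian}.
\end{proof}

\section{Proofs of auxiliary facts}\label{sectionaux}
This section concerns ordinary Brownian motion on $M$, and uses only \S\ref{geometry}(G1)--(G3). The methods are standard: Moser's logarithmic test function \cite{Moser}, and resistance estimates in the spirit of \cite{BCK}. The feature to note is the factor $\log\ell$, which comes from the cusp.

Write $[F]_n$ for the mean of $F$ over the cell $\{n\le x\le n+1,\ 1\le y\le2\}\subset K_n$. For $R\ge2\ell$, define the box
\[
Q(R,\ell)=\{|X-R|<\ell,\ y<\ell\}.
\]
By (G1) it is relatively compact and has volume $O(\ell)$.

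\begin{lemma}\label{resistance}
If $\ell\ge8$ and $0\le n'-n\le\ell$, then
\[
\big|[F]_n-[F]_{n'}\big|^2\lesssim\frac\ell{\log\ell}\,\mathcal E,\qquad\mathcal E=\int_{\{n\le x\le n'+1,\ 1\le y\le\ell^{1/3}\}}|\nabla F|^2.
\]
\end{lemma}
\begin{proof}
Let $F_n(y)$ be the mean of $F$ over $n\le x\le n+1$ at height $y$. By the Cauchy--Schwarz inequality in the vertical direction, $|F_n(y)-[F]_n|^2\lesssim\ell^{2/3}\mathcal E$ for $1\le y\le\ell^{1/3}$, and likewise for $n'$. In the horizontal direction,
\[
|F_n(y)-F_{n'}(y)|^2\lesssim\ell\iint F_x^2\,dx\,d\theta.
\]
Now average over $y\in[1,\ell^{1/3}]$ with respect to $dy/y$, which has total mass $\frac13\log\ell$.
\end{proof}

\begin{lemma}\label{harnack}
Let $\ell$ be large, $R\ge2\ell$, and $\alpha=\ell^{-2}\log\ell$. Suppose that $\phi>0$ is bounded and satisfies $\Delta\phi\le\alpha\phi$ weakly on $Q(R,\ell)$. Then
\[
\int_{Q(R,\ell/2)}|\nabla\log\phi|^2\lesssim\frac{\log\ell}\ell.
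\]
If $n$ and $n'$ are within $\ell/3$ of $R$, then $[\log\phi]_n=[\log\phi]_{n'}+O(1)$, and $\phi\gtrsim\exp[\log\phi]_n$ on $K_n$.
\end{lemma}
\begin{proof}
Let $\chi=\chi_0((X-R)/\ell)\,\chi_0(y/\ell)$, where $\chi_0$ is a smooth bump function supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$. By (G1),
\[
\int|\nabla\chi|^2\lesssim\ell^{-1}\Big(1+\int_1^\ell\frac{dy}y\Big)\lesssim\alpha\ell.
\]
Integrating $-\Delta\phi$ against $\chi^2/\phi$ gives
\begin{equation}\label{moser}
\int\chi^2\Big(\tfrac12|\nabla\log\phi|^2-\frac{\Delta\phi}\phi\Big)\le2\int|\nabla\chi|^2\lesssim\alpha\ell.
\end{equation}
Since $\int\chi^2\lesssim\ell$, the first claim follows. The second follows from the first and Lemma \ref{resistance}. The third is the weak Harnack inequality \cite[Theorem 8.18]{GT} on a ball of fixed radius in $\Hyp^3$, combined with Jensen's inequality.
\end{proof}

\begin{lemma}\label{exit}
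Let $R,\ell,\alpha$ be as in Lemma \ref{harnack}, and let $\sigma$ be the exit time from $Q(R,\ell)$. If $X(z)=R$ and $y(z)\le2$, then
\[
\EE^0_z[1-e^{-\alpha\sigma}]=\alpha\int_0^\infty e^{-\alpha s}\,\PP^0_z(\sigma>s)\,ds\gtrsim1.
\]
\end{lemma}
\begin{proof}
Call the left side $\phi(z)$. Then $0<\phi<1$ and $-\Delta\phi=\alpha(1-\phi)$ in the box. By \eqref{moser}, $\int\chi^2(1/\phi-1)\lesssim\ell$. So $[1/\phi]_{n'}\lesssim1$ for some $n'$ within $\ell/3$ of $R$, and $[\log\phi]_{n'}\ge-C$ by Jensen's inequality. Lemma \ref{harnack} gives $\phi\gtrsim1$ on $K_{\lfloor R\rfloor}$. By (G2) and the minimum principle in the tubes, $\phi(z)\gtrsim1$.
\end{proof}

\begin{lemma}\label{occupation}
For $z\in K_n$ we have $\EE^0_z\int_0^\infty\one_{K_n}(\gamma_s)\,ds\lesssim n/\log(2+n)$.
\end{lemma}
\begin{proof}
Put $r=n/\log(2+n)$. Since $\Omega\ne\emptyset$, the manifold $M$ is transient, so $[F]_1^2\lesssim\int|\nabla F|^2$ for all compactly supported $F$. With Lemma \ref{resistance}, this gives $[F]_n^2\lesssim r\int|\nabla F|^2$.

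Let $F$ solve $-\Delta F=\one_{K_n}$ with zero boundary values in a large relatively compact domain, and extend it by zero. Harnack's inequality with bounded right side gives $\sup_{K_n}F\lesssim1+[F]_n$. Hence
\[
[F]_n^2\lesssim r\int|\nabla F|^2=r\int_{K_n}F\lesssim r\,(1+[F]_n).
\]
So $\sup_{K_n}F\lesssim r$. Now let the domain increase to $M$.
\end{proof}

\end{document}
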